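\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{claim}{Claim}[section]
\numberwithin{equation}{section}
\def\tr{\operatorname{tr}}
\def\Ric{\operatorname{Ric}}
\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}
\def\K{K\"ahler }
\def\KR{K\"ahler-Ricci }
\def\e{\varepsilon}
\def\ddb{\sqrt{-1}\partial\bar\partial}
\def\WP{\omega_{\mathrm{WP}}}
\def\one{\mathbf{1}}

\begin{document}

\title{On the optimal convergence rate of K\"ahler-Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the speed at which the normalized K\"ahler-Ricci flow collapses a compact K\"ahler manifold with semi-ample canonical line bundle and intermediate Kodaira dimension. Away from the singular fibers, the flow converges to the generalized K\"ahler-Einstein metric at the rate $e^{-t}$ in every $C^k$ norm. The rate is optimal for every initial metric, and no assumption is made on the singular fibers.
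\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega_0)$ be a compact \K manifold whose canonical line bundle is semi-ample. This paper is about the long-time solution of the normalized \KR flow
\begin{equation}\label{flow}
\partial_t\omega(t)=-\Ric(\omega(t))-\omega(t),\qquad \omega(0)=\omega_0 .
\end{equation}
A suitable pluricanonical system $|\ell K_X|$ maps $X$ onto a normal variety with connected fibers, $f:X\to\Sigma\subset\mathbb{CP}^M$. We write $\dim\Sigma=m$ and $\dim X=N=m+n$, and assume $m,n>0$. Let $S\subset\Sigma$ consist of the singular points of $\Sigma$ and the critical values of $f$, and put $\Sigma^\circ=\Sigma\setminus S$, $X^\circ=f^{-1}(\Sigma^\circ)$. For $z\in\Sigma^\circ$, the fiber $X_z$ carries a unique Ricci-flat \K metric $\omega_{F,z}$ in the class of $\omega_0|_{X_z}$. Functions and forms on $\Sigma$ are identified with their pull-backs.

Song-Tian \cite{ST07,ST12} showed that $\omega(t)$ converges weakly to a current $\omega_\Sigma$, which is a \K metric on $\Sigma^\circ$ with $\Ric(\omega_\Sigma)=-\omega_\Sigma+\WP$, where $\WP\geq0$ is the Weil-Petersson form. The convergence on $X^\circ$ was upgraded to $C^0_{\rm loc}$ by Tosatti-Weinkove-Yang \cite{TWY18} and to $C^\alpha_{\rm loc}$ by Chu-Lee \cite{CL}. Hein-Lee-Tosatti \cite{HLT} then proved convergence in $C^\infty_{\rm loc}$, as conjectured by Song-Tian, together with $|\Ric(\omega(t))+\omega_\Sigma|_{\omega(t)}\to0$ locally uniformly. More recently, Kong \cite{Kong} estimated derivatives of the Ricci curvature, Lee-Tosatti-Zhang \cite{LTZ} proved Gromov-Hausdorff convergence, and Zhang-Zhang \cite{ZZ} proved uniform convergence of the scalar curvature. In the collapsing case these results give no rate for $\omega(t)-\omega_\Sigma$. Exponential decay estimates are available in some situations where the fibers do not degenerate, see \cite{Gill,TWY15}, but to our knowledge no rate was known for a general fibration, even in $C^0_{\rm loc}$.

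We obtain the optimal rate in all $C^k$ norms.

\begin{thm}\label{main}
Let $X$ be a compact \K manifold with semi-ample canonical line bundle and Kodaira dimension $0<m<\dim X$, and let $\omega(t)$ solve \eqref{flow}. For every $k\in\mathbb N$ and every compact set $K\subset X^\circ$ there is $C$ such that for all $t\geq0$,
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(i)] $\|\omega(t)-\omega_\Sigma\|_{C^k(K,\omega_0)}\leq Ce^{-t}$;
\item[(ii)] $\|e^t\omega(t)|_{X_z}-\omega_{F,z}\|_{C^k(X_z,\omega_0)}\leq Ce^{-t}$ for all $z\in f(K)$;
\item[(iii)] $\|\Ric(\omega(t))+\omega_\Sigma\|_{C^k(K,\omega_0)}+\sup_K|\Ric(\omega(t))+\omega_\Sigma|_{\omega(t)}\leq Ce^{-t}$.
\end{enumerate}
\end{thm}

The rate in (i) cannot be improved for any $X$ or $\omega_0$, because
\[
\int_{X_z}(\omega(t)-\omega_\Sigma)\wedge\omega_0^{n-1}=e^{-t}\int_{X_z}\omega_0^n\qquad\text{for all }z\in\Sigma^\circ .
\]
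Thus $e^t(\omega(t)-\omega_\Sigma)$ is bounded in $C^\infty_{\rm loc}(X^\circ)$ and stays away from zero. We do not prove that it converges.

Although Theorem \ref{main} is a local statement, errors created at the singular fibers spread over the whole base, so a global estimate is needed. This is Theorem \ref{L1}: modulo constants, the \K potential converges at the rate $e^{-t}$ in $L^1(X)$. The obstacle is that the semi-Ricci-flat form need not be semi-positive \cite{CGP}. Following Braun-Choi-Schumacher \cite{BCS,BCS2}, we bound its negative part by $\WP$ times a lower bound for the Green function of the fiber. To control the latter we prove logarithmic bounds for the squared diameters and the potentials of the Ricci-flat fibers. For projective one-parameter degenerations such bounds are due to Li-Tosatti \cite{LT} and Li \cite{Li}; our proof for \K families over any base uses the Moser-Trudinger inequality of Dinh-Marinescu-Vu \cite{DMV}. Near the singular fibers, the logarithmic loss is compensated exactly by the decay of the Weil-Petersson mass. Farther away it is removed by averaging along the fibers. A Doeblin type argument for the heat equation then gives the $L^1$ estimate. The smooth estimates of \cite{HLT} are used only in the last section, to pass from $L^1$ to $C^k$.

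\section{Preliminary}

This section fixes the notation and records the known results that we use. Constants $C,c>0$ never depend on time or on the fiber. We write $\e=e^{-t}$, $\omega=\omega(t)$ and $\Delta=\tr_\omega\ddb$.

\subsection{Known estimates for \KR flow}
Let $\chi=\ell^{-1}f^*\omega_{FS}$ and let $\Omega$ be a smooth volume form on $X$ with $\ddb\log\Omega=\chi$. With $\theta_t=(1-\e)\chi+\e\omega_0$, we have $\omega=\theta_t+\ddb\varphi$, where
\[
\dot\varphi+\varphi=\log\frac{e^{nt}\omega^N}{\Omega},\qquad\varphi(0)=0 .
\]
Let $\rho\in C^\infty(X^\circ)$ be such that $\omega_F=\omega_0+\ddb\rho$ restricts to $\omega_{F,z}$ on each fiber. We normalize it by
\begin{equation}\label{norm}
\sum_{j=0}^n\int_{X_z}\rho\,\omega_F^j\wedge\omega_0^{n-j}=0 .
\end{equation}
By \cite{ST12} (see also \cite[\S5]{To}), $\omega_\Sigma=\chi+\ddb v$, where $v$ is a bounded $\chi$-plurisubharmonic function, pulled back from $\Sigma$ and smooth on $X^\circ$, and $\binom Nn\omega_\Sigma^m\wedge\omega_F^n=e^v\Omega$ on $X^\circ$. Put $V_0=\int_Xe^v\Omega=\binom Nn\int_X\chi^m\wedge\omega_0^n$ and
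\[
\mu=V_0^{-1}e^v\Omega,\qquad \psi=\dot\varphi+\varphi-v,\qquad \nu_t=e^\psi\mu=V_0^{-1}e^{nt}\omega^N .
\]
Then $\mu(X)=1$ and $\nu_t(X)=1+O(\e)$. The conditional measure of $\mu$ on $X_z$ is the probability measure $\mu_z$ proportional to $\omega_{F,z}^n$. We write $\bar u$ for the $\mu_z$-average of $u$, and $\Delta_F$ for the Laplacian of $\omega_{F,z}$. On $X^\circ$,
\begin{equation}\label{psi}
\begin{gathered}
e^\psi=\frac{\omega^N}{\binom Nn\e^n\omega_\Sigma^m\wedge\omega_F^n},\qquad \Ric(\omega)+\omega_\Sigma=-\ddb\psi,\\
\dot\psi=-R(\omega)-m=\Delta\psi+\tr_\omega\omega_\Sigma-m .
\end{gathered}
\end{equation}

\begin{lma}\label{known}
The following estimates hold for all $t\ge0$.
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(i)] \cite{ST16} $|\varphi|+|\psi|+|\dot\psi|+|\nabla(\dot\varphi+\varphi)|_\omega+\tr_\omega\chi\leq C$ on $X$. In particular $\chi\leq C\omega_\Sigma$ and $C^{-1}\mu\leq\nu_t\leq C\mu$.
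\item[(ii)] \cite{JS} $\diam(X,\omega)\leq C$.
\item[(iii)] \cite{FZ} On each compact subset of $X^\circ$, $\omega$ is uniformly equivalent to $\omega_\Sigma+\e\omega_0$.
\item[(iv)] \cite{HLT} On each compact subset of $X^\circ$, $\omega$, and hence $\varphi$, is uniformly bounded in $C^k(\omega_0)$ for every $k$.
\end{enumerate}
\end{lma}

\subsection{Heat equation along the flow}
Let $P_Tu$ be the value at time $T+1$ of the solution of $(\partial_t-\Delta)u=0$ with initial value $u$ at time $T$. The next lemma is a consequence of the diameter bound; compare the Sobolev inequality in \cite{ZZ}.

\begin{lma}\label{heat}
There is $c\in(0,1)$ such that for all $T\geq0$ and bounded $u\geq0$,
\[
c\int_Xu\,d\mu\leq P_Tu\leq c^{-1}\int_Xu\,d\mu .
\]
\end{lma}
\begin{proof}
Assume $\int u\,d\mu=1$, and let $u(t)$ be the solution. Since $\frac d{dt}\int u\,d\nu_t=\int\dot\psi u\,d\nu_t$, we have $\min u(t)\leq C$ and $\max u(t)\geq C^{-1}$ on $(T,T+1]$. For $T<s<t\leq T+1$ and $H=\max u(s)$, Zhang's gradient estimate \cite{Zh}, applied to the unnormalized flow, gives $|\nabla\log u|^2\leq\frac C{t-s}\log\frac Hu$ at time $t$. So $\sqrt{\log(H/u(t))}$ has oscillation at most $C(t-s)^{-1/2}$ by Lemma \ref{known}(ii). Squaring, we get $\log\frac H{\min u(t)}\leq\frac43\log\frac H{\max u(t)}+\frac C{t-s}$, that is,
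\begin{equation}\label{harnack}
4\log\max u(t)\leq\log\max u(s)+3\log\min u(t)+\frac C{t-s}.
\end{equation}
Thus $y_j=\log\max u(T+2^{-j})$ is a bounded sequence with $y_j\leq\frac14y_{j+1}+C2^j$. Iteration gives $y_1\leq C$, which implies the upper bound. The lower bound is \eqref{harnack} with $s=T+\frac12$ and $t=T+1$.
\end{proof}

\subsection{Inequalities on the fibers}
Suppose that $\lambda\geq1$ and that $D=\diam(X_z,\omega_{F,z})$ satisfies $D^2\leq\lambda$. The following facts only use $\Ric\geq0$, and their constants depend only on $n$. First, for $x_0\in X_z$, $a\in\mathbb R$ and $r>0$,
\begin{equation}\label{annulus}
\mu_z\{|d(x_0,\cdot)-a|\leq r\}\leq Cr/D .
\end{equation}
Indeed, by Bishop-Gromov the normalized area of $\partial B(x_0,s)$ is at most $2n\,\mu_z(B(x_0,s))/s$. The same inequality, centered at a point at distance $\geq D/2$ from $x_0$, gives $\mu_z(B(x_0,s))\leq Cs/D$. Second, Buser's inequality \cite{Bu} reads
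\begin{equation}\label{buser}
\int_{X_z}|u-\bar u|\,d\mu_z\leq C\sqrt\lambda\int_{X_z}|\nabla u|_{\omega_{F,z}}\,d\mu_z .
\end{equation}
Third, by \cite{LY} and the spectral gap $c/D^2$, the heat kernel of $\Delta_F$ with respect to $\mu_z$ satisfies $0\leq p_s\leq C(\lambda/s)^n$ for $s\leq\lambda$ and $|p_s-1|\leq Ce^{-cs/\lambda}$ for $s\geq\lambda$. So the Green function $G=\int_0^\infty(p_s-1)\,ds$ and its truncation $G_1=\int_1^\infty(p_s-1)\,ds$, which have mean zero in each variable, satisfy
\begin{equation}\label{green}
G\geq G_1-1,\qquad -C\lambda\leq G_1\leq C\lambda^{n+1}.
\end{equation}

We also need the following case of \cite[Theorem 1.2]{DMV}, combined with the Poincar\'e inequality on the unit ball $\mathbb B\subset\mathbb C^n$.

\begin{thm}[\cite{DMV}]\label{MT}
Suppose $u\in W^{1,2}(\mathbb B)$ and $\sqrt{-1}\partial u\wedge\bar\partial u\leq\Theta$, where $\Theta$ is a closed positive $(1,1)$-current of mass at most $A$. If $u_{\mathbb B}$ is the mean of $u$, then $\int_{\frac12\mathbb B}e^{c(u-u_{\mathbb B})^2}\leq C$, with $c,C$ depending only on $n$ and $A$.
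\end{thm}

\subsection{The Weil-Petersson form}
A real $(1,1)$-form $\tau$ on $X^\circ$ which is positive on the fibers splits as $\tau=\tau^V+\tau^H$, according to $\ker df$ and its $\tau$-orthogonal complement. Here $\tau^V\geq0$ has rank $n$, and $\tau^H$ is \emph{horizontal}, meaning a section of $f^*\Lambda^{1,1}\Sigma^\circ$. For any horizontal $\eta$,
\begin{equation}\label{block}
(\eta+\e\tau^V)^N=\tbinom Nn\e^n\eta^m\wedge\tau^n .
\end{equation}
We view $(1,1)$-forms also as Hermitian forms. For $\xi\in T^{1,0}_z\Sigma^\circ$, let $A_\xi$ be the fiberwise $\bar\partial$ of the $\omega_F$-horizontal lift of $\xi$. By \cite{BCS,BCS2},
\begin{equation}\label{geod}
-\Delta_F\big(\omega_F^H(\xi,\bar\xi)\big)=|A_\xi|^2-\WP(\xi,\bar\xi)\qquad\text{on }X_z .
\end{equation}
In particular $\WP(\xi,\bar\xi)=\int_{X_z}|A_\xi|^2d\mu_z$.

Fix a projective resolution $\tilde\Sigma\to\Sigma$, isomorphic over $\Sigma^\circ$, on which the preimage of $S$ is a simple normal crossing divisor $\bigcup D_i$. Let $L_i=-\log|\sigma_i|^2>1$, where $\sigma_i$ is a defining section of $D_i$. Choose a \K form $\tilde\omega$ on $\tilde\Sigma$ with $\pm\ddb L_i\leq\tilde\omega$ on $\Sigma^\circ$, and set $\Pi_i=L_i^{-2}\sqrt{-1}\partial L_i\wedge\bar\partial L_i$. Then
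\begin{equation}\label{poincare}
\WP\leq C\Big(\tilde\omega+\sum_i\Pi_i\Big).
\end{equation}
This is a standard consequence of Hodge theory, which we recall. Near a point of $\tilde\Sigma$, the set $\Sigma^\circ$ is a product of discs and punctured discs. Over its universal cover, the $\ell$-th power of the relative canonical bundle is trivial. After an \'etale cyclic cover of the family, the fibers therefore have trivial canonical bundle, and $\WP$ is the curvature of the line bundle $H^{n,0}$. This bundle lies in the real variation of Hodge structure on primitive cohomology polarized by $[\omega_0]$. By Griffiths' curvature formula, $\WP$ is bounded by a multiple of the pull-back of the invariant metric of the period domain. The latter is bounded by a multiple of the Poincar\'e metric, by the Schwarz lemma for horizontal maps \cite{GS,Sch}.

\section{Estimates near the singular fibers}

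Choose homogeneous polynomials $s_j$ of the same degree with common zero set $S$, scaled so that $L=-\log\sum_j|s_j|_{FS}^2\geq1$. If $S=\emptyset$, take $L=1$; the estimates of this section then hold by compactness. For some $\alpha>0$,
\begin{equation}\label{L}
\ddb L\leq C\chi\ \text{ on }X^\circ,\qquad\int_Xe^{\alpha L}d\mu<\infty .
\end{equation}
On $X_z$, the measure $\mu_z$ is proportional to $J^{-1}\omega_0^n$, where $J=\chi^m\wedge\omega_0^n/\Omega$ is comparable to $|\Lambda^mdf|^2$. The \L ojasiewicz inequality gives $e^{-CL}\leq J\leq C$, and likewise $C^{-1}L\leq\sum L_i\leq CL$ and $\tilde\omega\leq e^{CL}\chi$. Together with \eqref{poincare} and Lemma \ref{known}(i), this yields
\begin{equation}\label{poly}
e^{-CL}\omega_0^n\leq\mu_z\leq e^{CL}\omega_0^n\ \text{ on }X_z,\qquad \WP\leq e^{CL}\omega_\Sigma .
\end{equation}

\begin{prop}\label{fiber}
For all $z\in\Sigma^\circ$, we have $\diam(X_z,\omega_{F,z})^2\leq CL(z)$ and $\sup_{X_z}|\rho|\leq CL(z)$.
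\end{prop}

The proof rests on a form of Theorem \ref{MT} which is uniform in the fiber.

\begin{lma}\label{cluster}
Let $z\in\Sigma^\circ$, let $\tau\geq0$ be a smooth closed $(1,1)$-form on $X_z$ cohomologous to $\omega_0|_{X_z}$, and let $u$ be a Lipschitz function with $\sqrt{-1}\partial u\wedge\bar\partial u\leq\tau$ almost everywhere. Then there is a set $\mathcal B\subset\mathbb R$ with at most $C$ elements such that
\[
\int_{X_z}e^{c\dist(u,\mathcal B)^2}\omega_0^n\leq C .
\]
Consequently, for each $Q\geq1$ there is $C_Q$, independent of $z,\tau,u$, with
\begin{equation}\label{tail}
\mu_z\{\dist(u,\mathcal B)>C_Q\sqrt L\}\leq e^{-QL}.
\end{equation}
\end{lma}
\begin{proof}
The fibers have the same volume. By Bishop's theorem \cite{Bi}, their closure $\mathcal Z$ in the Hausdorff topology is a compact family of analytic sets of pure dimension $n$. Let $Z\in\mathcal Z$ and $p\in Z$. In coordinates centered at $p$, a generic linear projection $\pi:\mathbb C^N\to\mathbb C^n$ has $p$ as an isolated point of $Z\cap\ker\pi$. After rescaling, there is then a neighborhood $U=\mathbb B\times\mathbb B'$ of $p$, with $\pi$ as first projection, such that $Z$ does not meet $\overline{\mathbb B}\times\partial\mathbb B'$. The same holds for all $Z'\in\mathcal Z$ near $Z$. So $\pi:Z'\cap U\to\mathbb B$ is proper, hence a branched cover (possibly empty), and its degree is bounded in terms of the volume. We can choose finitely many such $\pi$ at $p$ so that the forms $\pi^*(dy^1\wedge\dots\wedge dy^n)$ span $\Lambda^{n,0}$.

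By compactness of $Z$ and of $\mathcal Z$, we obtain a finite list of pairs $(U_a,\pi_a)$ with the following property. For each $z$ there is a sublist for which the maps $\pi_a:X_z\cap U_a\to\mathbb B$ are branched covers of degree at most $C$, and
\begin{equation}\label{cover}
\omega_0^n\leq C\sum_a\one_{U_a\cap\pi_a^{-1}(\frac12\mathbb B)}\,\pi_a^*dV_{\mathbb C^n}\qquad\text{on }X_z .
\end{equation}

For each $a$ in the sublist, let $u_{a,1}(y)\leq u_{a,2}(y)\leq\cdots$ be the values of $u$ on the fiber of this cover over $y$, listed with multiplicity. These functions are bounded, and locally Lipschitz off the branch locus. At almost every point, $du_{a,k}$ is the differential of one local branch, so $\sqrt{-1}\partial u_{a,k}\wedge\bar\partial u_{a,k}\leq(\pi_a)_*\tau$. The right side is a closed positive current of mass at most $C\int_{X_z}\tau\wedge\omega_0^{n-1}\leq C$. The branch locus has zero capacity, so $u_{a,k}\in W^{1,2}(\mathbb B)$. Let $\mathcal B$ be the set of the means of all the $u_{a,k}$. The first assertion follows from Theorem \ref{MT} and \eqref{cover}, and then \eqref{tail} follows from \eqref{poly}.
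\end{proof}

\begin{proof}[Proof of Proposition \ref{fiber}]
Apply \eqref{tail} with $Q=1$, $\tau=\omega_{F,z}$ and $u=d(x_0,\cdot)$. For some $a\in\mathcal B$ we get $\mu_z\{|u-a|\leq C\sqrt L\}\geq c$. The diameter bound now follows from \eqref{annulus}. From here on we use \eqref{buser} and \eqref{green} with $\lambda=CL$.

Since $\Delta_F\rho\leq n$ and $G\geq-CL$, Green's formula gives $\rho\geq\bar\rho-CL$. By Markov's inequality, there is $a_0=\bar\rho+CL$ with
\[
\mu_z\{\rho\leq a_0\}\geq\tfrac12 .
\]
Let $x_0$ be a maximum point of $\rho$ on $X_z$. On a coordinate ball of $X$ of fixed size centered at $x_0$, write $\omega_0=\ddb\phi$ with $|\phi|\leq C$ and $\phi(x_0)=0$. The function $(\rho+\phi-\rho(x_0)+1)_+$ is plurisubharmonic on the part of $X_z$ in this ball, is at most $C$, and equals $1$ at $x_0$. By the mean value inequality on analytic sets, its support has $\omega_0$-volume at least $c$. Using \eqref{poly}, we find $a_1=\max_{X_z}\rho-C$ and a uniform $C_0\geq1$ with
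\[
\mu_z\{\rho\geq a_1\}\geq e^{-C_0L}.
\]

It remains to bound $B=a_1-a_0$, which we may assume positive. Choose a smooth convex $\gamma$ with $0\leq\gamma'\leq1$ and $\gamma''\geq1/(2B)$ on $[a_0,a_1]$. On $X_z$, put
\begin{gather*}
\tau=\omega_0+\ddb\gamma(\rho)=(1-\gamma')\omega_0+\gamma'\omega_F+\gamma''\sqrt{-1}\partial\rho\wedge\bar\partial\rho,\\
u=(2B)^{-1/2}\min\{(\rho-a_0)_+,B\}.
\end{gather*}
Lemma \ref{cluster} applies to this pair. If $B/L$ is large enough in terms of $Q$, then by \eqref{tail} there is an interval $[r,r+1]\subset(0,\sqrt{B/2})$ with $\mu_z\{r\leq u\leq r+1\}\leq e^{-QL}$. The function $\tilde u=\min\{(u-r)_+,1\}$ vanishes on $\{\rho\leq a_0\}$ and equals $1$ on $\{\rho\geq a_1\}$. Since $\int\tr_{\omega_{F,z}}\tau\,d\mu_z=n$, \eqref{buser} and the Cauchy-Schwarz inequality give
\[
e^{-C_0L}\leq\int_{X_z}|\tilde u-\bar{\tilde u}|\,d\mu_z\leq C\sqrt L\,e^{-QL/2},
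\]
with $C$ independent of $Q$. For a fixed large $Q$ this fails for every $L\geq1$. Hence $B\leq CL$, and the oscillation of $\rho$ on $X_z$ is at most $CL$. By \eqref{norm}, $\rho$ vanishes somewhere on $X_z$.
\end{proof}

Next we bound $\omega_F$ from below, keeping track of the part with mean zero.

\begin{lma}\label{lower}
There is a horizontal form $b$ on $X^\circ$ such that
\[
\omega_F\geq\omega_F^V+b-\WP,\qquad\int_{X_z}b\,d\mu_z=0,\qquad -CL\,\WP\leq b\leq CL^{n+1}\WP .
\]
\end{lma}
\begin{proof}
The fiber average of $\omega_F^H$ is a positive multiple of $f_*(\omega_F^{n+1})$. By \eqref{norm}, this equals $f_*(\omega_0^{n+1})\geq0$. So \eqref{geod} and \eqref{green} give
\begin{align*}
\omega_F^H(\xi,\bar\xi)(x)&\geq\int_{X_z}G(x,y)|A_\xi|^2(y)\,d\mu_z(y)\\
&\geq\int_{X_z}G_1(x,y)|A_\xi|^2(y)\,d\mu_z(y)-\WP(\xi,\bar\xi).
\end{align*}
Define $b(\xi,\bar\xi)(x)$ as the last integral. Its properties follow from \eqref{green} with $\lambda=CL$.
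\end{proof}

The factor $L$ in Lemma \ref{lower} will be balanced by the following decay.

\begin{lma}\label{mass}
For $t\geq0$ and $1\leq R\leq e^t$, we have $\int_{\{L\geq R\}}\tr_\omega\WP\,d\nu_t\leq C/R$.
\end{lma}
\begin{proof}
For a form $\Theta$ on $\Sigma^\circ$, write $\langle\Theta\rangle=e^{nt}\int_{X^\circ}\Theta\wedge\omega^{N-1}$, which is a fixed multiple of $\int\tr_\omega\Theta\,d\nu_t$. We integrate by parts on a smooth modification of $X$ that maps holomorphically to $\tilde\Sigma$. A product of more than $m$ $(1,1)$-forms from the base vanishes, so
\begin{equation}\label{coh}
\langle\tilde\omega\rangle\leq C,\qquad e^{nt}\int\tilde\omega^2\wedge\theta_t^{N-2}\leq C .
\end{equation}
By \eqref{poincare} and $L\leq C\sum L_j$, it suffices to bound $\langle\one_{\{L_j\geq R\}}\tilde\omega\rangle$ and $\langle\one_{\{L_j\geq R\}}\Pi_i\rangle$ by $C/R$, for all $i,j$ and $1\leq R\leq e^t$.

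For $1\leq R<R'$, define $\gamma_{R,R'}$ by $\gamma_{R,R'}(0)=0$ and
$\gamma_{R,R'}'(x)=(\min\{1,R/x\}-R/R')_+$. The function $\gamma_{R,R'}(L_i)$ is $C^{1,1}$ on $\tilde\Sigma$. So $\Theta_i^{R,R'}=\tilde\omega-\ddb\gamma_{R,R'}(L_i)$ is a bounded closed form cohomologous to $\tilde\omega$, and
\[
R\one_{\{R<L_i<R'\}}\Pi_i\leq\Theta_i^{R,R'}\leq2\tilde\omega+R\Pi_i .
\]
As $\langle\Theta_j^{R,R'}\rangle=\langle\tilde\omega\rangle$, letting $R'\to\infty$ settles the case $i=j$.

For the other cases, let $\Theta$ be either $\tilde\omega$ or $\Theta_i^{1,R'}$ with $i\neq j$, and let $u=\gamma_{R,2R}(L_j)$. Then $0\leq u\leq\min\{L_j,R\}$, and $u\geq R/2$ on $\{L_j\geq R\}$. So it suffices to prove $\langle u\Theta\rangle\leq C$ uniformly in $R'$. We have
\[
\int u\,\Theta\wedge(\omega^{N-1}-\theta_t^{N-1})=\sum_{k=0}^{N-2}\int\varphi\,(\tilde\omega-\Theta_j^{R,2R})\wedge\Theta\wedge\omega^k\wedge\theta_t^{N-2-k}.
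\]
Each term is at most $2\sup|\varphi|\int\tilde\omega^2\wedge\theta_t^{N-2}\leq C\e^n$, by \eqref{coh}. Expanding $\theta_t^{N-1}$ and using $u\leq R$ in the terms which contain more than $n$ factors $\e\omega_0$, we get
\[
e^{nt}\int u\,\Theta\wedge\theta_t^{N-1}\leq C\int_{\tilde\Sigma}L_j\,\Theta\wedge\tilde\omega^{m-1}+C\e R .
\]
The last integral is bounded independently of $R'$. Indeed $\Theta\leq 2\tilde\omega+\Pi_i$ with $i\neq j$ (or $\Theta=\tilde\omega$), and $|\log|z_2||\,|z_1|^{-2}(\log|z_1|)^{-2}$ is integrable near the origin of $\mathbb C^2$.
\end{proof}

\section{$L^1$ estimate of \KR flow}

Set
\[
W=e^t(\varphi-v),\qquad a(t)=\int_XW(t)\,d\mu .
\]
We now prove the global estimate behind Theorem \ref{main}. It implies in particular that $\omega(t)-\omega_\Sigma=O(e^{-t})$ as currents on all of $X$.

\begin{thm}\label{L1}
There is $C$ such that for all $s,t\geq0$ with $|s-t|\leq1$,
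\[
\int_X|W(t)-a(t)|\,d\mu\leq C,\qquad|a(t)-a(s)|\leq C .
\]
\end{thm}

\begin{proof}
Since $W$ is bounded on bounded time intervals, we only consider $T\geq T_0$ with $T_0$ large, and $t\in[T,T+1]$.

We first truncate $\rho$. By Proposition \ref{fiber}, there is $\Lambda>0$ such that $-2\Lambda L\leq\rho-\Lambda L\leq-L$. Let $\Gamma=2\Lambda/\alpha$, with $\alpha$ as in \eqref{L}. Let $\kappa$ be a smooth convex function with $\kappa(x)=\frac12$ for $x\leq0$ and $\kappa(x)=x$ for $x\geq1$. Define
\[
\Psi=\kappa(\rho-\Lambda L+\Gamma T)-\Gamma T,\qquad U=W+v-\Psi .
\]
The function $\Psi$ is constant near $f^{-1}(S)$, hence smooth on $X$. It does not depend on $t$, and $|\Psi|\leq CL$. Thus
\begin{equation}\label{UW}
\|U-W\|_{L^1(\mu)}\leq C .
\end{equation}
Below, $\kappa'$ is evaluated at $\rho-\Lambda L+\Gamma T$. We have $L\leq\Gamma T$ wherever $\kappa'>0$. On the set $Z=\{\kappa'<1\}$ we have $2\Lambda L>\Gamma T-1$, so $\mu(Z)\leq Ce^{-T}$ by \eqref{L}. By \eqref{poly} and Lemma \ref{lower}, we can fix a small $\delta>0$, independent of $T$, such that
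\[
\kappa'=1\quad\text{and}\quad|b|_{\omega_\Sigma}\leq e^{T/4}\qquad\text{on }\{L\leq\delta T\}.
\]

\begin{claim}\label{super}
Let $\beta=\one_{\{L\leq\delta T\}}\tr_{\omega_\Sigma}b$. There is a function $\sigma\geq0$ with $\int_X\sigma\,d\nu_t\leq C$ such that $(\partial_t-\Delta)U\geq\beta-\sigma$ on $X$ in the sense of distributions.
\end{claim}
\begin{proof}[Proof of Claim \ref{super}]
We have $U=e^t\varphi-(e^t-1)v-\Psi$, and $\chi+\ddb v$ is a positive current. So the part of $-\Delta U$ carried by $f^{-1}(S)$ is a nonnegative measure, and it suffices to argue on $X^\circ$. There $\omega=\hat\omega+\e\ddb U$, with
$\hat\omega=(1-\e)\omega_\Sigma+\e(\omega_0+\ddb\Psi)$, and $\partial_tU=e^t\psi$. Hence
\begin{equation}\label{evol}
\e(\partial_t-\Delta)U=\psi+\tr_\omega\hat\omega-N .
\end{equation}
By convexity of $\kappa$ and \eqref{L}, $\omega_0+\ddb\Psi\geq\kappa'\omega_F-C\omega_\Sigma$. Lemma \ref{lower} then gives
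\[
\hat\omega\geq\eta+\e\kappa'\omega_F^V-\e\,\Xi,
\]
where, for a uniform $C_1$,
\[
\eta=(1-C_1\e)\omega_\Sigma+\e\one_{\{L\leq\delta T\}}b,\qquad\Xi=\big(1+C_1T\one_{\{L>\delta T\}}\big)\WP .
\]
For $T_0$ large, $\eta$ is a positive horizontal form, and Taylor expansion gives $\log(\eta^m/\omega_\Sigma^m)\geq\e\beta-C\e$. Outside $Z$, the inequality $x-1\geq\log x$ for the eigenvalues, \eqref{block} and \eqref{psi} give
\[
\tr_\omega(\eta+\e\omega_F^V)-N\geq\log\frac{(\eta+\e\omega_F^V)^N}{\omega^N}=\log\frac{\eta^m}{\omega_\Sigma^m}-\psi\geq\e\beta-C\e-\psi .
\]
On $Z$ we have $\beta=0$, and we only use $\hat\omega\geq-\e\,\Xi$ and $\psi\geq-C$. By \eqref{evol}, the inequality of the claim holds with
\[
\sigma=C+Ce^T\one_Z+\tr_\omega\Xi .
\]
Its integral is bounded by the estimate of $\mu(Z)$ and Lemma \ref{mass}, applied with $R=1$ and $R=\delta T$.
\end{proof}

We have no uniform $L^1$ bound for $\beta$, but it has mean zero on each fiber, and the fibers are small.

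\begin{claim}\label{step}
$\big\|\big(W(T+1)-P_TW(T)\big)_-\big\|_{L^1(\mu)}\leq C$, where $x_-=\max\{-x,0\}$.
\end{claim}
\begin{proof}[Proof of Claim \ref{step}]
Given a smooth function $0\leq\zeta_1\leq1$, solve the conjugate heat equation $\partial_t\zeta+\Delta\zeta+\dot\psi\zeta=0$ on $[T,T+1]$ with $\zeta(T+1)=\zeta_1$. Since $|\dot\psi|\leq C$, the maximum principle and the identity
$\frac d{dt}\int\zeta^2d\nu_t=\int(2|\nabla\zeta|^2-\dot\psi\zeta^2)\,d\nu_t$ give
\begin{equation}\label{energy}
0\leq\zeta\leq C,\qquad\int_T^{T+1}\!\!\int_X|\nabla\zeta|_\omega^2\,d\nu_t\,dt\leq C .
\end{equation}
By duality and Claim \ref{super},
\begin{equation}\label{dual}
\int_X\big(U(T+1)-P_TU(T)\big)\zeta_1\,d\nu_{T+1}\geq\int_T^{T+1}\!\!\int_X\beta\zeta e^\psi\,d\mu\,dt-C .
\end{equation}
For a function $u$ on $X$ we have $|\nabla(u|_{X_z})|^2_{\omega_{F,z}}\leq|\nabla u|_\omega^2\tr_{\omega_{F,z}}(\omega|_{X_z})$, and the last trace has $\mu_z$-average $n\e$. So \eqref{buser} and Proposition \ref{fiber} give
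\[
\int_{X_z}|u-\bar u|\,d\mu_z\leq C\sqrt{\e L}\,\Big(\int_{X_z}|\nabla u|_\omega^2\,d\mu_z\Big)^{1/2}.
\]
We apply this to $u=\zeta e^{\dot\varphi+\varphi}$, for which $|\nabla u|_\omega\leq C(1+|\nabla\zeta|_\omega)$ by Lemma \ref{known}(i). Since $v$ is bounded and constant on fibers, and $\bar\beta=0$,
\[
\Big|\int_X\beta\zeta e^\psi d\mu\Big|\leq Ce^{T/4}\sqrt{Te^{-T}}\,\big(1+\|\nabla\zeta\|_{L^2(\nu_t)}\big).
\]
By \eqref{energy}, the right side of \eqref{dual} is at least $-C$. As $\zeta_1$ is arbitrary, the claim holds with $U$ in place of $W$. We conclude by \eqref{UW} and Lemma \ref{heat}.
\end{proof}

We can now finish the proof. By Jensen's inequality,
\begin{equation}\label{jensen}
a'(t)=e^t\int_X\psi\,d\mu\leq e^t\log\nu_t(X)\leq C .
\end{equation}
For $T\geq T_0+1$, define
\begin{gather*}
\underline a(T)=\inf_XP_{T-1}W(T-1),\qquad D(T)=a(T)-\underline a(T),\\
E(T)=\big(W(T)-P_{T-1}W(T-1)\big)_- .
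\end{gather*}
The function $Y=W(T)-\underline a(T)+E(T)$ is nonnegative. By Claim \ref{step}, $|\int Yd\mu-D(T)|\leq C$, so $D(T)\geq-C$. Applying Lemma \ref{heat} to $Y$ and to $E(T)$, we get
\begin{equation}\label{doeblin}
\underline a(T+1)\geq\underline a(T)+cD(T)-C .
\end{equation}
Together with \eqref{jensen}, this gives $D(T+1)\leq(1-c)D(T)+C$. So $D$ is bounded. Hence $Y$, and therefore $W(T)-a(T)$, is bounded in $L^1(\mu)$. Finally, \eqref{doeblin} now gives $a(T+1)\geq a(T)-C$, and with \eqref{jensen} this bounds the oscillation of $a$ on unit intervals.
\end{proof}

\section{$C^k$ estimate of \KR flow}

In this section, for a time-dependent tensor $u$ on $X^\circ$, we write $u=O(\e^p)$ if $\|u\|_{C^k(K,\omega_0)}\leq C_{k,K}\e^p$ for all $k$, all compact $K\subset X^\circ$ and all large $t$. Only spatial derivatives are involved. We write $u=O^-(\e^p)$ if $u=O(\e^{p'})$ for every $p'<p$. These bounds are preserved by spatial differentiation and fiber averaging, and exponents add under products. The Gagliardo-Nirenberg inequalities, used with a sufficiently high top order, give the following rule:
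\begin{equation}\label{interp}
\begin{gathered}
\text{if $u=O^-(1)$ and $\|u\|_{L^1(K)}\leq C_{K,p'}\e^{p'}$ for all $K$ and $p'<p$,}\\
\text{then $u=O^-(\e^p)$.}
\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to consider large $t$. Let $w=\varphi-(1-\e)v-\e\rho$. Then $w=O(1)$ by Lemma \ref{known}(iv). Also $e^tw=W+v-\rho$, so $\|w\|_{L^1(K)}\leq C(1+t)\e$ by Theorem \ref{L1}. Hence $w=O^-(\e)$ by \eqref{interp}. Write
\[
e^tw=u+q,\qquad u=e^t\bar w,\qquad\bar q=0,\qquad\tau=\omega_F+\ddb q .
\]
Then $u,q=O^-(1)$ and $\psi=\dot w+w=\e(\dot u+\dot q)$. On the fibers $\tau=e^t\omega$, which is locally uniformly equivalent to $\omega_F$ by Lemma \ref{known}(iii). So the $\tau$-horizontal lifts, the form $\tau^H$ and the fiberwise volume ratio $h=\tau^n/\omega_F^n$ are all $O^-(1)$. Moreover $\bar h=1$, and $h$ is locally bounded above and below. We have
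\begin{equation}\label{split}
\begin{gathered}
\omega=(1-\e)\omega_\Sigma+\e\ddb u+\e\tau=\eta+\e\tau^V,\\
\eta=(1-\e)\omega_\Sigma+\e\ddb u+\e\tau^H=\omega_\Sigma+O^-(\e).
\end{gathered}
\end{equation}
Let $\Delta_\tau$ be the fiberwise Laplacian of $\tau$, and let $(\ddb\psi)^H$ be the restriction of $\ddb\psi$ to the $\tau$-horizontal space. By \eqref{block} and \eqref{psi},
\begin{align}
e^\psi&=h\,\eta^m/\omega_\Sigma^m,\label{MA}\\
\dot\psi&=e^t\Delta_\tau\psi+\tr_\eta(\ddb\psi)^H+\tr_\eta\omega_\Sigma-m .\label{psieq}
\end{align}
In particular $\psi=O^-(1)$. Put $\psi^\perp=\psi-\bar\psi$.

\medskip
{\bf Step 1: $\psi$ and $q$ are $O^-(\e)$.}
Since $|\dot\psi|\leq C$, \eqref{psieq} gives $|\Delta_\tau\psi|\leq C_{K,p}\e^p$ on $K$ for every $p<1$. Multiply $\Delta_\tau\psi$ by $\psi^\perp$ and integrate against $\tau^n$ over a fiber. The Poincar\'e inequality gives the same bound for $\|\psi^\perp\|_{L^2(X_z)}$, so $\psi^\perp=O^-(\e)$ by \eqref{interp}. Averaging \eqref{MA} gives $\int e^\psi d\mu_z=1+O^-(\e)$. Therefore $\psi=O^-(\e)$ and $h=1+O^-(\e)$. On each fiber,
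\[
(h-1)\omega_F^n=\ddb q\wedge\sum_{j=0}^{n-1}\tau^j\wedge\omega_F^{n-1-j}.
\]
Multiplying by $q$ and integrating, we get $\|q\|_{L^2(X_z)}\leq C_K\|h-1\|_{L^2(X_z)}$. So $q=O^-(\e)$.

\medskip
{\bf Step 2: proof of (i).}
Now $\tau^H=\omega_F^H+O^-(\e)$, and \eqref{split} gives
\[
\eta^m/\omega_\Sigma^m=1+\e\big(\Delta_{\omega_\Sigma}u+\tr_{\omega_\Sigma}\omega_F^H-m\big)+O^-(\e^2).
\]
Average \eqref{MA} again, using $\bar h=1$, $h-1=O^-(\e)$ and $\int e^\psi d\mu_z=1+\e\dot u+O^-(\e^2)$. The result is a linear heat equation on $\Sigma^\circ$:
\[
\dot u-\Delta_{\omega_\Sigma}u=\int_{X_z}\tr_{\omega_\Sigma}\omega_F^H\,d\mu_z-m+O^-(\e)=O(1).
\]
By Theorem \ref{L1}, $u(t)-a(T)$ is bounded in $L^1_{\rm loc}(\Sigma^\circ)$, uniformly in $T$ and $t\in[T-1,T]$. Interior parabolic estimates, applied to the equation and its spatial derivatives, give $u-a(t)=O(1)$. Hence $\ddb u=O(1)$ and $\dot u=O(1)$. By \eqref{split}, $\omega=\omega_\Sigma+O(\e)$, which is (i). We also obtain $\eta=\omega_\Sigma+O(\e)$ and $\bar\psi=O(\e)$.

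\medskip
{\bf Step 3: proof of (ii) and (iii).}
Write \eqref{psieq} as $\partial_t\psi^\perp=e^t\Delta_F\psi^\perp+\mathcal E-\bar{\mathcal E}$, where
\[
\mathcal E=e^t(\Delta_\tau-\Delta_F)\psi^\perp+\tr_\eta(\ddb\psi)^H+\tr_\eta\omega_\Sigma-m .
\]
The operator $\Delta_F$ does not depend on $t$, and its spectral gap is locally uniform in $z$. So $y_j=\|\Delta_F^j\psi^\perp\|_{L^2(\mu_z)}$ satisfies
\[
y_j'\leq-c_Ke^ty_j+\|\Delta_F^j\mathcal E\|_{L^2(\mu_z)}.
\]
Comparing with multiples of $e^{-(p+1)t}$, we see that $\mathcal E=O(\e^p)$ implies $y_j\leq C_{j,K}\e^{p+1}$ for all $j$.

By Step 1, $\mathcal E=O^-(\e)$. Hence $\psi^\perp=O^-(\e^2)$ by \eqref{interp}, and so $\psi=O(\e)$. By \eqref{psi}, this is the $C^k$ estimate in (iii). By \eqref{MA} we get $h=1+O(\e)$. Since $h-1=\Delta_Fq+O^-(\e^2)$, elliptic estimates on the fibers give $\|q\|_{C^k(X_z)}\leq C\e$, which is (ii).

These bounds improve the estimate of $\mathcal E$ to $\mathcal E=O(\e)$. Thus $y_j\leq C_{j,K}\e^2$ for all $j$, and $\|\psi^\perp\|_{C^2(X_z)}\leq C\e^2$. Finally, by Lemma \ref{known}(iii), on $K$ we have
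\[
|\ddb\psi|_\omega\leq C|\ddb\bar\psi|_{\omega_\Sigma}+C\e^{-1/2}|\ddb\psi^\perp|_{\omega_0}+C\e^{-1}\big|\ddb\psi^\perp|_{X_z}\big|_{\omega_0}\leq C\e .
\]
By \eqref{psi}, this is the remaining estimate in (iii).
\end{proof}

\end{document}
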